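# On the generating hypothesis for generalized Moore spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Freyd's generating hypothesis holds when the sphere is replaced by the family of generalized Moore spectra. At every prime, an essential map of finite spectra is nonzero on homotopy groups with coefficients in some generalized Moore spectrum. It is detected by a $v_n$-periodic family which remains nonzero in the $K(n)$-local category. It follows that homotopy groups with Moore coefficients give a fully faithful algebraic model of the homotopy category of finite $p$-local spectra.

## 1 Introduction

Freyd's generating hypothesis [Fre] asserts that a map of finite spectra which is zero on homotopy groups is null. Devinatz and Hopkins proposed to study it one chromatic height at a time (see [Dev]). The $E(n)$-local and $K(n)$-local categories are accessible by descent, since they are categories of comodules over co-operation coalgebras [Mat], [Tor].

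This approach has met two difficulties. First, the expected analogues of the hypothesis are false. It fails in the $K(n)$-local category by Barthel [Bar], for $BP_*BP$-comodules and motivic spectra by Ma–Xu [MX], and equivariantly by Ma–Shi–Xu–Zhang [MSXZ]. Second, the telescope conjecture is false by Burklund–Hahn–Levy–Schlank [BHLS]. So one cannot assume that a class constructed by descent comes from a periodic family in a finite spectrum.

In this paper we prove the hypothesis for the standard test objects of chromatic homotopy theory, the generalized Moore spectra $\mathbb S/(p^{i_0},v_1^{i_1},\dots,v_{n-1}^{i_{n-1}})$.

**Theorem 1** (cf. Theorem 6.1). *Let $f:X\to Y$ be an essential map of finite $p$-local spectra. For infinitely many $n$ there are a generalized Moore spectrum $M$ of type $n$ and a class $x\in\pi_*(X\otimes M)$ such that $f_*x$ is nonzero in $\pi_*(Y\otimes M)$, and even in $\pi_*L_{K(n)}(Y\otimes M)$.*

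Freyd observed that his hypothesis would make $\pi_*$ fully faithful. His argument applies to our coefficients.

**Theorem 2** (cf. Theorem 6.2). *The functor $X\mapsto(\pi_*(X\otimes M))_M$, from the homotopy category of finite $p$-local spectra to graded modules over the category of generalized Moore spectra, is fully faithful.*

We do not prove Freyd's original conjecture, which asks that $M=\mathbb S$ suffice in Theorem 1.

The class $x$ is constructed telescopically and detected by descent. Using the ambidexterity theorem of Carmeli–Schlank–Yanovski [CSY1], we construct a map
$$\theta:\mathbb S^{B\mathrm{GL}_m(\mathbb F_p)}\longrightarrow L_{T(t)}L_{T(t+m)}\mathbb S .$$
For fixed $m$ and large $t$ it retains the stable cohomotopy of the finite subgroups of $\mathrm{GL}_m(\mathbb Z_p)$.

**Theorem 3** (cf. Theorem 5.5). *Let $Y$ be a finite spectrum and $P\subset\mathrm{GL}_m(\mathbb Z_p)$ a finite subgroup. Suppose $g\in Y^0(B\mathrm{GL}_m(\mathbb F_p))$ is nonzero on a finite skeleton of $BP$. Then for infinitely many $t$ the class $\theta(g)$ is nonzero in $\pi_0(Y\otimes L_{K(t)}L_{K(t+m)}\mathbb S)$.*

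The proof uses a two-tower isomorphism in characteristic $p$. In coheight one this isomorphism, and the cohomology of the space on its second side, are due to Barthel–Mann–Ray–Schlank–Senger–Weinstein–Zhou [BMR+]. The space of independent tuples which occurs in higher coheight is used in [OAI]. We prove the versions that we need.

We also need that an essential map is $K(t)$-locally essential for suitable large $t$, in a filtration bounded independently of $t$. Hovey [Hov] derived the statement without the bound from the chromatic splitting conjecture. We give a direct argument.

The paper is organized as follows. In §2 we fix notation and record a lemma on periodic families. In §3 we use the Segal conjecture to detect an essential map on a finite subgroup of $\mathrm{GL}_m(\mathbb Z_p)$. In §4 we approximate the sphere by homotopy fixed points of Lubin–Tate spectra for solvable groups. In §5 we construct $\theta$ and prove Theorem 3. In §6 we prove Theorems 1 and 2. In §7 we prove Proposition 5.2, a vanishing theorem in $p$-adic geometry used in §5.

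## 2 Notation

We fix a prime $p$, and all spectra are $p$-local. We write $\mathbb S$ for the sphere, $\otimes$ for the smash product, $DX$ for the dual of $X$, and $X^A=F(\Sigma^\infty_+A,X)$ for a space $A$. Homotopy fixed points are always taken for groups without a profinite topology.

The generalized Moore spectrum of type $0$ is $\mathbb S$. One of type $j+1$ is the cofiber of a $v_j$-self map [HS] of one of type $j$. Each has a bottom cell $\mathbb S\to M$. We use the following facts from [HoS].

* There is a tower $\{M_I\}$ of generalized Moore spectra of type $n$ with $Z\simeq\lim Z\otimes M_I$ for every $K(n)$-local $Z$.
* If $Z$ is finite, the groups $\pi_iL_{K(n)}(Z\otimes M_I)$ are finite, so $\pi_iL_{K(n)}Z$ is naturally profinite.

We put $k=\overline{\mathbb F}_p$. We denote by $\Gamma_n$ the Honda formal group of height $n$ and put $G_n=\mathrm{Aut}(\Gamma_n/k)$. For a perfect ring $R$ and a formal group $\Gamma$ of height $n$ over $R$, let $E(R,\Gamma)$ be the Lubin–Tate spectrum. If $A$ is an even periodic $K(n)$-local commutative algebra, the space of algebra maps $E(R,\Gamma)\to A$ is the set of maps from $(R,\Gamma)$ to $\pi_0A/I_n$ with its formal group [Lur2, Thm. 5.0.2].

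**Lemma 2.1.** *Let $f:X\to Y$ be a map of finite spectra, and let $M$ be a generalized Moore spectrum of type $t$, where $1\le t<n$. Suppose that*
$$\pi_*(X\otimes M\otimes L_{T(t)}L_{T(n)}\mathbb S)\longrightarrow\pi_*(Y\otimes M\otimes L_{K(t)}L_{K(n)}\mathbb S)$$
*is nonzero. Then $\pi_*(X\otimes M')\to\pi_*L_{K(n)}(Y\otimes M')$ is nonzero for some generalized Moore spectrum $M'$ of type $n$.*

*Proof.* The source is obtained from $\pi_*L_{T(n)}(X\otimes M)$ by inverting a $v_t$-self map, which acts invertibly on the target. So there is $x\in\pi_*L_{T(n)}(X\otimes M)$ whose image $y\in\pi_*L_{K(n)}(Y\otimes M)$ is nonzero.

Let $v$ be a $v_t$-self map of $M$. The homotopy limit of $L_{K(n)}(Y\otimes M)$ along $v$ is $F(v^{-1}DM,L_{K(n)}Y)=0$. Since the homotopy groups are compact, no nonzero class is divisible by all powers of $v$. Hence $y$ stays nonzero when $M$ is replaced by $M/v^a$ for large $a$.

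Repeating this step we reach $M'$ of type $n$. Now $L_{T(n)}(X\otimes M')$ is a telescope, so a multiple of $x$ by a $v_n$-self map comes from $\pi_*(X\otimes M')$. ∎

## 3 Stable cohomotopy of finite linear groups

In this section we show that an essential map of finite spectra acts nontrivially on the image of the stable cohomotopy of $\mathrm{GL}_m(\mathbb F_p)$ in that of a finite subgroup of $\mathrm{GL}_m(\mathbb Z_p)$. In §3.1 we detect the map on the classifying space of some finite $p$-group. In §3.2 we pass to general linear groups.

### 3.1 Classifying spaces of finite $p$-groups

The following lemma is in the spirit of the Kan–Thurston theorem [KT].

**Lemma 3.1.** *If $f:X\to Y$ is an essential map of finite spectra, then $\pi_*(f\otimes BW_{0+})\ne0$ for some finite $p$-group $W_0$.*

*Proof.* A suspension of $DX$ is a retract of $\Sigma^\infty|K|$ for a finite flag complex $K$. The polyhedral product $(S^1,1)^K$ is the classifying space of a right-angled Artin group. The $p$th power map makes $(S^1,\mu_p)^K$ a regular cover of it of $p$-power degree. We write this cover as $B\Pi$.

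The pair $(D^1,S^0)$ is a retract of $(S^1,\mu_p)$, and $\Sigma|K|$ is a stable summand of $(D^1,S^0)^K$ by [BBCG]. Thus a suspension of $DX$ is a retract of $\Sigma^\infty_+B\Pi$. This gives $h\in\pi_*(X\otimes B\Pi_+)$ with $f_*h\neq0$. By finite generation, $f_*h$ is nonzero in $\pi_*(Y/p^a\otimes B\Pi_+)$ for some $a$.

By Lorensen [Lor], a right-angled Artin group has the same mod $p$ cohomology as its pro-$p$ completion. By dévissage and Shapiro's lemma, so does $\Pi$. Hence $B\Pi\to\{BW_0\}$ is a pro-isomorphism on mod $p$ homology, where $W_0$ runs over the finite $p$-group quotients of $\Pi$. It is then a pro-isomorphism on $Y/p^a$-homology in each degree. So $f_*h$ is nonzero on some $BW_0$. ∎

### 3.2 Finite subgroups of $\mathrm{GL}_m(\mathbb Z_p)$

**Lemma 3.2.** *For every finite group $W_0$ there are a $p$-group $L$ of order greater than $p$ and homomorphisms $W_0\to\mathrm{Aut}(L)\to\mathrm{Out}(L)\to W_0$ whose composite is the identity.*

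*Proof.* By Frucht [Fru], $W_0$ is the automorphism group of a finite cubic graph. Subdivide every edge. The new graph has the same automorphism group, girth at least $5$, and all degrees at least $2$. Let $A$ be its right-angled Artin group and put
$$L=A/A^{p^2}[A,A]^p[[A,A],A].$$
Then $W_0$ acts on $L$.

The Frattini quotient of $L$ has the vertices as a basis. Mapping $L$ to Heisenberg groups, we see that the commutator pairing of vectors $a,b$ vanishes exactly when $a_vb_w=a_wb_v$ for all distinct non-adjacent vertices $v,w$. Let $a^\perp$ be the space of such $b$.

If $a$ is supported at one vertex, then $\dim a^\perp\ge3$. Suppose the support $J$ of $a$ has at least two vertices. Then $\dim a^\perp$ is the number of components of the complementary graph on $J$, plus the number of common neighbours of $J$. This is at most $2$, since the graph has no triangles or squares.

So an automorphism of $L$ permutes the coordinate lines and preserves adjacency. This defines $\mathrm{Out}(L)\to W_0$. ∎

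For a finite group $G$, let $\mathbb A(G)$ be the $K$-theory spectrum of finite $G$-sets. It is the sum of the spectra $\Sigma^\infty_+B(N_G(H)/H)$ over conjugacy classes of subgroups $H$. There is a map $\mathbb A(G)\to\mathbb S^{BG}$ compatible with restriction. For a $p$-group it is a $p$-adic equivalence, by Carlsson's proof of the Segal conjecture [Car]. A finite $G$-set $\Omega$ with a commuting action of a group $W$ defines a map $\tau_\Omega:\Sigma^\infty_+BW\to\mathbb A(G)$.

**Proposition 3.3.** *Let $f:X\to Y$ be an essential map of finite spectra. There are an integer $m\geq 1$, a finite $p$-subgroup $P\subset\mathrm{GL}_m(\mathbb Z_p)$ and a class $g\in\pi_*X^{B\mathrm{GL}_m(\mathbb F_p)}$ such that $f_*g$ is nonzero on a finite skeleton of $BP$.*

*Proof.* Take $W_0$ and $L$ as in Lemmas 3.1 and 3.2. Let $V=\mathbb F_p[L]$, with basis $(e_l)_{l\in L}$. Let $N$ be the normalizer of $L$ in $\mathrm{GL}(V)$ and put $W=N/L$. Since $\mathrm{Aut}(L)\subset N$ and $W$ maps to $\mathrm{Out}(L)$, the group $W_0$ is a retract of $W$. So there is $h\in\pi_*(X\otimes BW_+)$ with $f_*h\neq0$.

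Let $N_p$ be a Sylow $p$-subgroup of $N$. Put $P=V\rtimes N_p$, and let $K=V\rtimes L$, a normal subgroup of $P$. The group $P$ acts faithfully on the augmentation ideal $\Lambda\cong\mathbb Z_p^m$ of $\mathbb Z_p[V]$. The map $\pi:\Lambda/p\to V$ given by $[v]-[0]\mapsto v$ identifies $V$ with the coinvariants for the translation subgroup. We put
$$\Omega=L\backslash\mathrm{Surj}(\Lambda/p,V).$$
This set has commuting actions of $\mathrm{GL}(\Lambda/p)$ and $W$.

We claim that $\Omega^K=L\backslash N\pi\cong W$. The elements of $N\pi$ give fixed points. Conversely, a fixed point is represented by a surjection $\sigma$ which is equivariant for some homomorphism $\rho:K\to L$.

By Nakayama's lemma, $[e_1]-[0]$ generates the $\mathbb F_p[K]$-module $\Lambda/p$. So $u=\sigma([e_1]-[0])$ generates $V$ over $\mathbb F_p[\rho(K)]$. Hence $\rho$ is onto, and $V$ is free on $u$ over $\mathbb F_p[L]$. Put $z=\rho(e_1)$. Computing $\sigma([e_1+e_l]-[0])$ in two ways gives
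$$\rho(e_l)-1=(z-1)\rho(l)\qquad\text{in }\mathbb F_p[L].$$
If $z\neq1$, then $\{z\rho(l),\rho(l)\}=\{\rho(e_l),1\}$ for all $l$. This puts $\rho(K)$ in the group of order $p$ generated by $z$, a contradiction. So $z=1$, and $\rho$ is trivial on $V$. Therefore $\sigma=a\pi$ with $a\in N$, which proves the claim.

Restriction to $P$ followed by passage to $K$-fixed points carries $\tau_\Omega$ to $\tau_{\Omega^K}:\Sigma^\infty_+BW\to\mathbb A(P/K)$. By the claim, this is the transfer to the Sylow subgroup $P/K$ of $W$, followed by the inclusion of a summand. It is therefore split injective. Thus $f_*\tau_\Omega(h)$ is nonzero in $\pi_*(Y\otimes\mathbb A(P))$.

Let $g$ be the image of $\tau_\Omega(h)$ in $\pi_*X^{B\mathrm{GL}_m(\mathbb F_p)}$. By the Segal conjecture, $f_*g$ is nonzero in $\pi_*(Y^\wedge_p)^{BP}$. The groups for the finite skeleta of $BP$ are compact, so there is no $\lim^1$ term. Hence $f_*g$ is nonzero on one of the skeleta. ∎

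## 4 Lubin–Tate spectra and solvable groups

In this section we detect a nonzero homotopy class of a finite spectrum in homotopy fixed points of a Postnikov section of a Lubin–Tate spectrum. The degree of the section is independent of the height. In §4.1 we define the groups. In §4.2 we compare their cohomology with the Adams–Novikov $E_2$-term. In §4.3 we pass to spectra.

### 4.1 The groups

Let $C$ be an algebraically closed field containing $k$. For an integer $\ell\geq 2$ we put
$$q=p^\ell,\qquad t=\ell(q-1),\qquad E=E(C,\Gamma_t).$$
Let $\mathfrak m$ be the maximal ideal of $E_0$, and let $\chi$ be the character of $G_t$ on $E_2/\mathfrak m$.

Let $\Pi$ be the Frobenius endomorphism of $\Gamma_t$ and put $\varpi=\Pi^\ell$. The subring $W(\mathbb F_q)[\varpi]$ of $\mathrm{End}(\Gamma_t)$ is commutative. Since $(q-1)^2$ divides $p^t-1$, there is a group $\mu\subset G_t$ of Teichmüller elements of order $(q-1)^2$. For $\tau\in\mu$ and $\alpha\in\mathbb F_q^\times$ we have
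$$\tau[\alpha]\varpi\tau^{-1}=[\tau^{1-q}\alpha]\varpi .$$
We obtain a $\mu$-equivariant homomorphism from a permutation module,
$$\mathbb Z_p[\mathbb F_q^\times]\longrightarrow G_t,\qquad\langle\alpha\rangle\mapsto1+[\alpha]\varpi .$$

Fix an integer $N_0\geq1$. Let $\Sigma\subset\mathbb Z/(q-1)$ be the set of residues of sums of at least one and at most $N_0$ powers of $p$. It is stable under multiplication by $p$. So there is a $\mu$-stable summand $A\subset\mathbb Z_p[\mathbb F_q^\times]$ such that $A\otimes C$ has the basis
$$\sum_\alpha\alpha^{-s}\langle\alpha\rangle,\qquad s\in\Sigma.$$
We put $H=A\rtimes\mu$, with its homomorphism to $G_t$.

On a module of finite length on which an open subgroup of $A$ acts trivially, the discrete and continuous cohomology of $A$ agree. This follows from the case of $\mathbb Z_p$ acting trivially on $C$.

We say that a vector has *weight* $w\in\mathbb Z/(q-1)^2$ if $\mu$ acts on it by $\chi^{-w}$. Thus $H^*(H,\chi^w\otimes-)$ is the part of weight $w$ in $H^*(A,-)$.

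### 4.2 Comparison with the Adams–Novikov $E_2$-term

We regard $O=E_*/p$ as an ungraded ring, with the action of $H$ twisted by $\chi^{-w}$ in degree $2w$. Let $u\in E_2$ be the standard generator. The maximal ideal $\mathfrak n=(\mathfrak m,u-1)$ of $O$ is stable under the twisted action. We have equivariant maps
$$E_{2w}/(p,\mathfrak m^N)\longrightarrow\chi^w\otimes O/\mathfrak n^N.$$

**Proposition 4.1.** *Fix integers $w$, $i_0$ and $N_0$. If $\ell$ is large, then for $\max(w,0)<N\le N_0$ and $i\le i_0$ the natural map*
$$\mathrm{Ext}^{i,2w}_{MU_*MU}(MU_*,MU_*/p)\otimes C\longrightarrow H^i(H,\chi^w\otimes O/\mathfrak n^N)$$
*is an isomorphism.*

We begin with a resolution of $O$. Choose $r=p^c>w$ with $c\geq 1$, and assume $\ell>c$. Let $(L,LB)$ be the sub-Hopf algebroid of $(MU_*/p,MU_*MU/p)$ generated in degrees less than $2r$. It classifies formal group laws and strict isomorphisms modulo terms of degree $r+1$. Its cobar complex $\mathcal C^s=LB^{\otimes_Ls}$ computes Ext in degree $2w$. Put
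$$O^s=O\otimes_LLB^{\otimes_L(s+1)}=O^0\otimes_L\mathcal C^s,$$
again with the twisted action. The elements of $\mathcal C^s_{2w'}$ are $A$-invariant and have weight $w'$.

The ring $O^0$ classifies deformations of $\Gamma_t$ in characteristic $p$ together with a coordinate modulo degree $r+1$. Let $\mathfrak n\subset O^s$ also denote the maximal ideal given by the Honda law with all coordinates standard. It is $H$-stable, because $1+[\alpha]\varpi$ is the identity modulo degree $q>r$. The standard coordinate on $E$ gives an extra degeneracy of $O\to O^\bullet$ which preserves $\mathfrak n$. Hence $O^\bullet/\mathfrak n^N$ is a resolution of $O/\mathfrak n^N$.

The polynomial generators of $L$ are part of a regular system of parameters of $O^0$ at $\mathfrak n$. Let $V$ be the quotient of the cotangent space by these generators. Its dimension is $(t-1+r)-(r-1)=t$.

**Lemma 4.2.** *We have $V=\bigoplus_{c<j\le c+\ell}V_j$ with $V_j\cong C[x]/x^{q-1}$. Up to inversion on $A$, the element $\langle\alpha\rangle$ acts on $V_j$ by $1+\alpha^{p^j}x$. The generator of $V_j$ has weight $(p^j-1)-(q-1)p^j$, and multiplication by $x$ has weight $-(q-1)p^j$.*

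*Proof.* A first order deformation of the Honda law is given by a symmetric $2$-cocycle $\xi(x,y)$ on $\Gamma_t$ with values in the additive group. The dual $V^\vee$ is the space of such cocycles of order greater than $r$, modulo coboundaries of series of order greater than $r$. An automorphism $\gamma$ in the image of $H$ acts by $\xi\mapsto\gamma'(0)^{-1}\gamma^*\xi$.

Pullback makes $V^\vee$ a module over $\mathrm{End}(\Gamma_t)$. Indeed, $(\gamma+\delta)^*\xi-\gamma^*\xi-\delta^*\xi$ is, up to sign, the coboundary of $\xi(\gamma x,\delta x)$. In particular $\Pi^t=p$ acts as zero.

By Lazard's lemma, the leading term of a cocycle of order $d$ is a multiple of the standard cocycle $C_d$, and each $C_d$ occurs. If $d$ is not a power of $p$, then $C_d$ is, up to a unit, the leading term of the coboundary of $x^d$. The coboundary of $x^{p^j}$ has leading term $C_{p^{j+t}}$, up to a unit.

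Choose $\xi_{c+1}$ of order $p^{c+1}$ which is an eigenvector for the Teichmüller elements, and put $\xi_{j+1}=\Pi^*\xi_j$. Then $\xi_j$ has order $p^j$. The $t$ classes $\xi_j$ with $c<j\le c+t$ span $V^\vee$, so they form a basis.

Pullback by a Teichmüller element $[\alpha]$ multiplies $\xi_j$ by $\alpha^{p^j}$, and $\varpi^*\xi_j=\xi_{j+\ell}$. The basis vector dual to $\xi_j$ has weight $p^j-1$. We let $V_j$ be spanned by the duals of $\xi_{j+a\ell}$ for $0\le a\le q-2$. The stated weights follow from $q^a\equiv1+a(q-1)$ modulo $(q-1)^2$. ∎

**Lemma 4.3.** *Let $b\le N_0$. Every weight of $H^i(A,\mathrm{Sym}^bV)$ has the form*
$$\sum_{a=1}^b(p^{j_a}-1)+(q-1)\beta,\qquad c<j_a\le c+\ell. \tag{1}$$
*Here $\beta$ is a sum of powers of $p$ whose number of terms is bounded in terms of $N_0$ and $i$, for all large $\ell$. If $b=0<i$, the sum $\beta$ is not empty.*

*Proof.* First we reduce to power series rings. Let $R_j=C[[x]]$, with the action and weights of Lemma 4.2. Then $V_j=R_j/x^{q-1}R_j$, and $x^{q-1}$ has weight $0$. The Koszul complex resolves $\mathrm{Sym}^dV_j$ by the completed modules $\Lambda^aR_j\otimes\mathrm{Sym}^{d-a}R_j$.

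A strict polynomial functor has a finite resolution by summands of sums of tensor products of divided powers [Don], [FrS]. Only finitely many functors occur for a given $N_0$. So it suffices to treat a completed tensor product of divided powers of the $R_j$ of total degree $b$.

Such a module is a ring of invariants
$$Q=C[[x_1,\dots,x_b]]^{\mathfrak S},$$
where $x_a$ belongs to $R_{j_a}$ and $\mathfrak S$ is a product of symmetric groups. It is a power series ring in elementary symmetric functions. The element $\langle\alpha\rangle$ acts on $Q$ by multiplication by
$$\prod_a(1+\alpha^{p^{j_a}}x_a)=1+\sum_{s\in\Sigma}\alpha^se_s .$$
Here $e_s$ is the sum of the monomials $\prod_{a\in J}x_a$ over the nonempty sets $J$ with $\sum_{a\in J}p^{j_a}\equiv s$ modulo $q-1$.

Write $C[[A]]=C[[X_s:s\in\Sigma]]$, where $X_s$ is a $\mu$-eigenvector lifting $\sum_\alpha\alpha^{-s}\langle\alpha\rangle$. Then $X_s$ acts by an element congruent to $-e_s$ modulo the square of the ideal $(e_s)_{s\in\Sigma}$. So the two sequences differ by an invertible equivariant matrix over $Q$. Therefore the continuous cohomology $H^*(A,Q)$ is the Koszul cohomology of the $e_s$. The exterior generator attached to $s$ has weight $(q-1)s$. This proves the lemma for $b=0$.

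Next we show that the $e_s$ vanish simultaneously only at the origin. For large $\ell$ the residues of the $j_a$ leave a long gap in $\mathbb Z/\ell$. After a cyclic shift they have representatives $j'_a\geq0$ with $\sum p^{j'_a}<q-1$. Modulo the $e_s$, the polynomial $\prod_a(1+T^{p^{j'_a}}x_a)$ is then equal to $1$. Each factor is a unit in a polynomial ring, so each $x_a$ is nilpotent.

It follows that the Koszul cohomology is finite dimensional. It also follows that it can be computed with $Q$ replaced by its top local cohomology at the origin, shifted by $b$. This module has a basis of monomials in the elementary symmetric functions with all exponents negative. In a block of $d$ variables such a monomial has degree at most $-d$. By Lemma 4.2 its weight has the form (1).

It remains to bound the number of terms. The list of nonzero polynomials $e_s$ is determined by a partition of the set of nonempty subsets of $\{1,\dots,b\}$. So only finitely many lists occur as $\ell$ varies. For each list the Koszul cohomology is represented by cochains involving finitely many monomials. The indices with $e_s=0$ contribute only exterior generators, and a class of degree $i$ involves at most $i$ of them. This gives the bound. ∎

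*Proof of Proposition 4.1.* Fix $s$. The module $O^s/\mathfrak n^N$ has a finite filtration whose quotients are $\mathrm{Sym}^bV$ tensored with a monomial in the generators of $\mathcal C^s$, of total polynomial degree less than $N$. The monomial has a bounded nonnegative weight. So we have to determine when (1) is congruent modulo $(q-1)^2$ to an integer $w'\le w$ which is bounded independently of $\ell$.

Write $j_a=j_a'+\epsilon_a\ell$ with $0\le j'_a<\ell$ and $\epsilon_a\in\{0,1\}$. Write $\sum p^{j'_a}=r_0+qr_1$ with $0\le r_0<q$. Then (1) equals
$$(r_0+r_1-b)+(q-1)\Big(\beta+r_1+\sum_a\epsilon_ap^{j'_a}\Big).$$
We have $r_1\le b$, and the $p$-adic digit sum of $r_0$ is at most $b$. So for large $\ell$ the number $r_0$ is not within bounded distance of $q$. The congruence modulo $q-1$ therefore gives $r_0+r_1-b=w'$.

The second bracket is then divisible by $q-1$. Its digit sum is bounded, whereas a positive multiple of $q-1$ has digit sum at least $\ell(p-1)$. So the bracket is zero. Hence $\beta=0$ and $w'=\sum(p^{j_a}-1)$. Since $p^{c+1}-1>w$, this forces $b=0$ and $w'=0$. By Lemma 4.3 the cohomological degree is $0$.

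Thus, in any fixed range of degrees and for large $\ell$, the cohomology $H^*(H,\chi^w\otimes O^s/\mathfrak n^N)$ is $\mathcal C^s_{2w}\otimes C$, concentrated in degree $0$. Here we use $N>w$. The resolution $O^\bullet/\mathfrak n^N$ now gives the proposition. ∎

### 4.3 Detection of homotopy classes

We first realize the $\mathfrak m$-adic filtration by spectra with a group action.

**Lemma 4.4.** *There is a tower of $G_t$-equivariant spectra $E\to E[N]$ with $\pi_jE[N]=E_j/\mathfrak m^{N-j}$ for $j\leq N$.*

*Proof.* Let $K=E/\mathfrak m$, with a structure of associative $E$-algebra. The coinduced algebra $K'=\prod_{\gamma\in G_t}\gamma^*K$ has a semilinear action of $G_t$.

Each $\gamma^*K$ is the quotient of $E$ by a regular sequence generating $\mathfrak m$, so it is equivalent to $K$ as an $E$-module. Thus $K'$ admits a $K$-module structure, and $K$ is a $K'$-module. So $K$ and $K'$ give the same Adams spectral sequence in $E$-modules from the $E_2$-page on.

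For the module $E$ this spectral sequence has $E_2^{s,s+j}=\mathfrak m^sE_j/\mathfrak m^{s+1}E_j$. It collapses and gives the $\mathfrak m$-adic filtration [BL]. Hence $\mathrm{Tot}\,\tau_{\ge N}(K'^{\otimes_E(\bullet+1)})$ has homotopy groups $\mathfrak m^{N-j}E_j$ for $j\le N$. We let $E[N]$ be the cofiber of its map to $E$. ∎

**Theorem 4.5.** *Let $Z$ be a finite spectrum and $0\ne z\in\pi_0Z$. There are integers $d$ and $N_0$ such that, for all large $\ell$, the image of $z$ in $\pi_0\big((\tau_{\le2d}E)^{hH}\otimes Z\big)$ is nonzero.*

*Proof.* Let $\mathbb S^{\ge w}=\mathrm{Tot}\,\tau_{\ge2w}MU^{\otimes(\bullet+1)}$. This spectrum is $w$-connective, and it is $\mathbb S$ for $w\le0$. Its $w$th graded piece has $\pi_{2w-i}=\mathrm{Ext}^{i,2w}$. Since $E\otimes MU^{\otimes(\bullet+1)}$ is a split resolution of $E$, we have compatible equivariant maps $\mathbb S^{\ge w}\to\tau_{\ge2w}E$.

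Choose $a$ such that $z$ is nonzero in $Z'=Z/p^a$. Choose $d$ such that the cells of $Z'$ have dimensions in $[-d+2,d-2]$. Let $\mathbb S_{W(C)}$ be the spherical Witt vectors of $C$. Then $z$ is nonzero in the source of the map
$$\mathbb S_{W(C)}\otimes(\mathbb S/\mathbb S^{\ge d+1})\otimes Z'\longrightarrow(\tau_{[-2d,2d]}E[N])^{hH}\otimes Z' .$$
Let $F_N$ be the fiber of this map, for $N>2d$.

We say that a tower of groups indexed by $N$ is *uniformly null* if the following holds. For every $N$ there is $N'\geq N$, independent of $\ell$ and $N_0$, such that the transition map from $N'$ to $N$ is zero whenever $N_0$ is large and $\ell$ is large compared with $N_0$. This property passes to subquotients and extensions.

We claim that $\{\pi_0F_N\}$ is uniformly null. We filter by the cells of $Z$, by powers of $p$, and by $w\in[-d,d]$. The $p$-torsion of $E_{2w}/\mathfrak m^{N+1}$ maps to zero in $E_{2w}/\mathfrak m^N$. So it suffices to show that, in each degree, the cohomology of the cone of
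$$\mathcal C^\bullet_{2w}\otimes C\longrightarrow R\Gamma(H,E_{2w}/(p,\mathfrak m^N))$$
is uniformly null.

Choose $p^e\ge N$. Then $u^{p^e}$ is invariant in $O/\mathfrak m^N$ for the twisted action. So $E_{2w}/(p,\mathfrak m^N)$ is an equivariant summand of $\chi^w\otimes O/(\mathfrak m^N,u^{p^e}-1)$. For $N'\geq N+p^e$ the transition map therefore factors as
$$E_{2w}/(p,\mathfrak m^{N'})\longrightarrow\chi^w\otimes O/\mathfrak n^{N'}\longrightarrow E_{2w}/(p,\mathfrak m^N).$$
The claim now follows from Proposition 4.1.

Fix $N$ and take $N'$ as in the claim. If $z$ mapped to zero at level $N'$, it would lift to $\pi_0F_{N'}$. The image of the lift in $\pi_0F_N$ is zero, so $z$ would be zero. Hence $z$ is nonzero in $\pi_0\big((\tau_{[-2d,2d]}E)^{hH}\otimes Z'\big)$. By the choice of $d$, this group is unchanged if we replace $\tau_{[-2d,2d]}E$ by $\tau_{\le2d}E$. ∎

## 5 Classes in the iterated telescopic sphere

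In this section we fix $t,m\geq1$ and put $n=t+m$. In §5.1 we study the ring over which the $p$-divisible group of height $n$ splits on the stratum of height $t$. In §5.2 we describe its quotient by $G_n$. In §5.3 we construct the map $\theta$, and in §5.4 we prove Theorem 3.

### 5.1 The splitting algebra

Let $\kappa$ be the ring of locally constant $k$-valued functions on a profinite set. Let $E'=E(\kappa,\Gamma_n)$, and let $\mathbf G$ be its $p$-divisible group. The ring $\pi_0E'^{B(\mathbb Z/p^j)^m}$ classifies tuples $x^{(j)}\in\mathbf G[p^j]^m$. After $K(t)$-localization, $\mathbf G$ has a connected part $\mathbf G^0$ of height $t$ and an étale quotient of height $m$.

Let $\Psi_j$ be the direct factor of $L_{K(t)}E'^{B(\mathbb Z/p^j)^m}$ on which $x^{(j)}$ is a basis of the étale quotient. Using $x^{(j)}=p\,x^{(j+1)}$ we put
$$\Psi(E')=L_{K(t)}\,\mathrm{colim}_j\Psi_j .$$
This is Stapleton's splitting algebra [Sta]. It is a commutative $E'$-algebra with an action of $\mathrm{GL}_m(\mathbb Z_p)$. The transchromatic character theorem [Sta], [Lur3] gives an equivalence
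$$L_{K(t)}\big(\Psi(E')\otimes_{E'}E'^{A}\big)\simeq\Psi(E')^{\mathrm{Map}(B\mathbb Z^m,A)}, \tag{2}$$
natural in the $\pi$-finite $p$-space $A$. We use it only for classifying spaces of elementary abelian groups.

Put $\mathcal O=\pi_0E'/I_t=\kappa[[u_t,\dots,u_{n-1}]]$. Let $D_j$ be the finite $\mathcal O$-algebra classifying tuples $x^{(j)}$ such that, for $x^{(1)}=p^{j-1}x^{(j)}$, there is an equality of divisors
$$\mathbf G[p]=p^t\sum_{a\in\mathbb F_p^m}[a\cdot x^{(1)}].$$
After $u_t$ is inverted, this condition says that $x^{(j)}$ is a basis of the étale quotient. So $\pi_0\Psi(E')/I_t=D[u_t^{-1}]$, where $D=\mathrm{colim}\,D_j$. Let $J\subset D$ be the ideal generated by the coordinates of $x^{(1)}$. The next lemma follows Weinstein's description of the Lubin–Tate tower [Wei].

**Lemma 5.1.** *The ring $D$ is perfect, and $\Psi(E')\simeq E(D[u_t^{-1}],\mathbf G^0)$. If $\kappa=k$, the $J$-adic completion of $D$ is $k[[y_1^{1/p^\infty},\dots,y_m^{1/p^\infty}]]$, where $y_i=\lim_j(x_i^{(j)})^{p^{n(j-1)}}$.*

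*Proof.* Modulo the $x_i^{(j)}$, the equality of divisors says that $\mathbf G$ has height $n$, so all $u_a$ vanish. Hence $\kappa[[x_1^{(j)},\dots,x_m^{(j)}]]\to D_j$ is onto. For $\kappa=k$ it is an isomorphism, since $D_j$ has dimension $m$. The general case follows by completed base change.

Over $\mathcal O$ we have $[p](x)=g(x^{p^t})$ for a power series $g$. The lower coefficients of the Weierstrass polynomial of $g$ generate the ideal $(u)=(u_t,\dots,u_{n-1})$. In $D_1$ this polynomial is $\prod_a\big(T-(a\cdot x^{(1)})^{p^t}\big)$. So $\mathcal O$ maps into the $p$th powers in $D_1$, and $(u)\subset J^p$.

The equation $x_i^{(j)}=g((x_i^{(j+1)})^{p^t})$ now shows that $D_j$ maps into the $p$th powers in $D_{j+1}$. Thus $D$ is perfect. The resulting map $E(D[u_t^{-1}],\mathbf G^0)\to\Psi(E')$ is an isomorphism on homotopy modulo the regular ideal $I_t$. So it is an equivalence.

Modulo $(u)$ we have $x_i^{(j)}\equiv(x_i^{(j+1)})^{p^n}$. So the limit $y_i$ exists, and its $p^{n(j-1)}$th root is congruent to $x_i^{(j)}$. By Nakayama's lemma, the elements $(x_i^{(j)})^{p^{n(j-1)}}$ generate the same ideal of $D_j$ as the $x_i^{(1)}$. Therefore $D/J=k[y^{1/p^\infty}]/(y)$, and the $y_i$ generate $J$ in the completion. Applying powers of Frobenius and passing to the limit proves the last assertion. ∎

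### 5.2 The two towers

From now on $C=\mathbb C_p^\flat$. We work with v-sheaves on perfectoid spaces over $C$ [Sch2], and $\mathcal O_v$ denotes the structure sheaf. We write $\mathcal O(\lambda)$ for the standard bundles on the relative Fargues–Fontaine curve. We use the classification of bundles and its version in families: a bundle which is $\mathcal O(\lambda)$ at every geometric point is pro-étale locally $\mathcal O(\lambda)$ [FS, Chs. II, III].

Let $\mathcal N$ be the v-sheaf of extensions of $\mathcal O(1/t)$ by $\mathcal O$. Let $U=U_m\subset\mathcal N^m$ be the open subsheaf of tuples which are linearly independent over $\mathbb Q_p$ at every geometric point. The group $G_t\times\mathrm{GL}_m(\mathbb Z_p)$ acts on $U$.

**Proposition 5.2.** *We have $H^0(U,\mathcal O_v)=C$ and $H^i(U,\mathcal O_v)=0$ for $1\le i\le t$.*

The proof of Proposition 5.2 is given in §7.

Take $\kappa=k$. Let $\mathcal X(R,R^+)$ be the set of continuous $k$-algebra maps $D\to R^+$ which send $u_t$ to a unit of $R$. Let $\widetilde{\mathcal X}\to\mathcal X$ be the $G_t$-torsor of isomorphisms $\Gamma_t\cong\mathbf G^0_R$.

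**Proposition 5.3.** *There is a $G_t\times\mathrm{GL}_m(\mathbb Z_p)$-equivariant map $\widetilde{\mathcal X}\to U$ which is a $G_n$-torsor.*

*Proof.* We use the following facts from Dieudonné theory [SW, Lectures 15, 17].

* A $p$-divisible group over $R^+$ has a covariant Dieudonné module over $W(R^+)$. We normalize it so that $\mathbb Q_p/\mathbb Z_p$ gives the unit.
* The associated bundle on the curve depends only on the reduction of the group modulo a pseudo-uniformizer.
* The bundle of $\Gamma_n$ is $\mathcal O(1/n)$. Its sections are the points of the universal cover $\widetilde\Gamma_n$, which is also the universal cover of every deformation of $\Gamma_n$.

By Lemma 5.1, the map
$$(x^{(j)})_j\in(T_p\mathbf G)^m\subset\widetilde{\mathbf G}^m=\widetilde\Gamma_n^m$$
identifies continuous maps $D\to R^+$ with maps $y:\mathcal O^m\to\mathcal O(1/n)$. At a geometric point where $u_t\ne0$, the tuple is a basis of $T_p\mathbf G$. Where $u_t=0$, the Tate module has rank less than $m$. So $\mathcal X$ is the locus where the $y_i$ are linearly independent over $\mathbb Q_p$.

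Let $\mathcal Z$ be the sheaf of exact sequences
$$0\to\mathcal O^m\to\mathcal O(1/n)\to\mathcal O(1/t)\to0 .$$
We first identify its two quotients. Suppose the $y_i$ are independent at a geometric point. By stability, the saturation of the image of $y$ has degree at most $0$. The image is a quotient of $\mathcal O^m$, so it is saturated and trivial. By independence it has rank $m$. The cokernel has positive slopes and degree $1$, so it is $\mathcal O(1/t)$. Hence $\mathcal Z\to\mathcal X$ is a torsor under $\mathrm{Aut}\,\mathcal O(1/t)$.

An extension of $\mathcal O(1/t)$ by $\mathcal O^m$ has nonnegative slopes and degree $1$. It is $\mathcal O(1/n)$ exactly when it has no quotient $\mathcal O$, that is, when its $m$ classes are independent. Hence $\mathcal Z\to U$ is a torsor under $\mathrm{Aut}\,\mathcal O(1/n)$.

Next we embed $\widetilde{\mathcal X}$ in $\mathcal Z$. Consider a point of $\widetilde{\mathcal X}$. The tuple gives a map from $W(R^+)^m$ to the Dieudonné module of $\mathbf G$, which is split injective modulo $p$ over $R$. The integral Robba ring $\widetilde{\mathcal R}^{\mathrm{int}}_R$ is henselian along $p$, so the cokernel $Q$ over this ring is finite projective.

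The base change of $Q$ to $W(R)$ is the Dieudonné module of $\mathbf G_R^0\cong\Gamma_t$. In particular $p\varphi^t$ acts bijectively on $Q$. By Kedlaya–Liu [KL, Thm. 8.5.3], base change from $\widetilde{\mathcal R}^{\mathrm{int}}_R$ to $W(R)$ is an equivalence on finite projective modules with a bijective $\varphi^t$-semilinear map. So the given isomorphism descends uniquely to $Q$, and it commutes with $\varphi$. It induces an isomorphism $\mathcal O(1/t)\cong\mathrm{coker}\,y$. This construction is equivariant for $G_n\times G_t\times\mathrm{GL}_m(\mathbb Z_p)$. It identifies $\widetilde{\mathcal X}$ with a reduction of the torsor $\mathcal Z\to\mathcal X$ to $G_t$.

Finally, fix an isomorphism $\det\mathcal O(1/n)\cong\det\mathcal O(1/t)$. The determinant of a sequence is then an element of $\mathbb Q_p^\times$, and its valuation is a locally constant function $\nu:\mathcal Z\to\mathbb Z$. Each level set of $\nu$ is a $G_t$-torsor over $\mathcal X$ and a $G_n$-torsor over $U$. So $[\mathcal X/G_n]\cong[U/G_t]$. The restriction of $\nu$ to $\widetilde{\mathcal X}$ descends to this stack, which is connected by Proposition 5.2. Therefore $\widetilde{\mathcal X}$ is a level set of $\nu$. ∎

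### 5.3 The map $\theta$

Let $P\subset\mathrm{GL}_m(\mathbb Z_p)$ be a finite subgroup and $H\to G_t$ a homomorphism. We put $\Delta=H\times P$.

Let $\mathcal U$ be the category of strictly totally disconnected perfectoid spaces $S=\mathrm{Spa}(R,R^+)$ over $U$, with the usual bound on cardinality. The group $\Delta$ acts on it. We put
$$\mathcal E(S)=E(R,\Gamma_t),\qquad\mathbb B=\big(\lim_{\mathcal U}\mathcal E\big)^{h\Delta}.$$

The torsor of Proposition 5.3 is trivial over each $S\in\mathcal U$. Let $\kappa_S$ be the ring of locally constant $k$-valued functions on $S$. Two trivializations differ by an automorphism of $\Gamma_n$ over $\kappa_S$. So the torsor defines, functorially in $S$, a formal group of height $n$ over $\kappa_S$. Let $E'_S$ be its Lubin–Tate spectrum.

By Lemma 5.1 and the universal property of Lubin–Tate spectra, the definition of $\widetilde{\mathcal X}$ gives $\Delta$-equivariant maps of presheaves of commutative algebras
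$$E'_S\longrightarrow\Psi(E'_S)\longrightarrow\mathcal E(S).$$
The first presheaf is $K(n)$-local and the last is $K(t)$-local. So we obtain a map
$$L_{K(t)}L_{K(n)}\mathbb S\longrightarrow\mathbb B .$$
We also have the map $\mathbb S^{BP}\to E(C,\Gamma_t)^{h\Delta}\to\mathbb B$.

**Proposition 5.4.** *Let $G=\mathrm{GL}_m(\mathbb F_p)$. There is a map of spectra $\theta:\mathbb S^{BG}\to L_{T(t)}L_{T(n)}\mathbb S$, independent of $\Delta$, whose composite to $\mathbb B$ is homotopic to $\mathbb S^{BG}\to\mathbb S^{BP}\to\mathbb B$.*

*Proof.* We use two facts from [CSY1], [CSY2]. In a presentably symmetric monoidal $T(h)$-local category, limits and colimits over $\pi$-finite spaces agree. Dualizable objects are closed under these limits.

Let $\mathcal T$ be the $T(t)$-localization of $\mathrm{Ind}(\mathrm{Sp}_{T(n)}^{\mathrm{dual}})$, where $\mathrm{Sp}_{T(n)}^{\mathrm{dual}}$ is the category of dualizable $T(n)$-local spectra. The unit of the Ind-category is compact. Therefore $\mathrm{End}_{\mathcal T}(\mathbf 1)=L_{T(t)}L_{T(n)}\mathbb S$.

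For $Z\in\mathrm{Sp}_{T(n)}^{\mathrm{dual}}$, the $E'_S$-module $L_{K(n)}(E'_S\otimes Z)$ is perfect, by [Mat, Prop. 10.11] and base change. So the formula
$$\Phi(Z)(S)=\mathcal E(S)\otimes_{E'_S}L_{K(n)}(E'_S\otimes Z)$$
defines an exact symmetric monoidal functor. It extends to a symmetric monoidal functor preserving colimits,
$$\Phi:\mathcal T\longrightarrow\Big(\lim_{\mathcal U}\mathrm{Mod}_{\mathcal E(S)}(\mathrm{Sp}_{K(t)})\Big)^{h\Delta}.$$
In particular $\Phi$ preserves $\pi$-finite limits. On endomorphisms of the unit it induces the composite $L_{T(t)}L_{T(n)}\mathbb S\to L_{K(t)}L_{K(n)}\mathbb S\to\mathbb B$.

For a finite $\mathbb F_p$-vector space $V$, the group $BV^\vee$ acts on itself by translation. We put
$$\mathcal P(V)=\big((L_{T(n)}\mathbb S)^{BV^\vee}\big)^{hBV^\vee},$$
where the homotopy fixed points are formed in $\mathcal T$. This is a dualizable commutative algebra in $\mathcal T$, and it is covariant in $V$.

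The quotient of $\mathrm{Map}(B\mathbb Z^m,BV^\vee)$ by translation is its set of components. By (2), the algebra $\Phi\mathcal P(V)(S)$ is therefore a product of copies of $\mathcal E(S)$ indexed by $\mathrm{Hom}(V,\mathbf G^{\text{ét}}[p])$. The level structure identifies this set with $\mathrm{Hom}(V,\mathbb F_p^m)$, on which $\Delta$ acts through $P$. Maps of étale algebras are determined by $\pi_0$. So this description is coherently natural in $S$, $V$ and $\Delta$.

Take $V=\mathbb F_p^m$ and put
$$\mathcal Q=\mathrm{fib}\Big(\mathcal P(V)\to\lim_{0\ne V'\subset V}\mathcal P(V/V')\Big)^{hG}.$$
This is a dualizable object of $\mathcal T$ on which the ring $\mathbb S^{BG}$ acts. We define $\theta$ as the composite
$$\mathbb S^{BG}\longrightarrow\mathrm{End}_{\mathcal T}(\mathcal Q)\xrightarrow{\ \mathrm{trace}\ }\mathrm{End}_{\mathcal T}(\mathbf 1).$$

The functor $\Phi$ takes the fiber to the functions on the $G$-torsor $\mathrm{Iso}(V,\mathbb F_p^m)$. This torsor is pulled back along $BP\to BG$. So $\Phi(\mathcal Q)$ is the unit, and $\mathbb S^{BG}$ acts on it through $\mathbb S^{BP}$. Since $\Phi$ preserves traces, the proposition follows. ∎

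### 5.4 Nonvanishing

**Theorem 5.5.** *Let $Y$ be a finite spectrum and $P\subset\mathrm{GL}_m(\mathbb Z_p)$ a finite subgroup. Suppose $g\in\pi_0Y^{B\mathrm{GL}_m(\mathbb F_p)}$ is nonzero on a finite skeleton of $BP$. Let $t=\ell(p^\ell-1)$ with $\ell$ large. Then there is a generalized Moore spectrum $M$ of type $t$ such that $\theta(g)$ is nonzero in*
$$\pi_0(Y\otimes M\otimes L_{K(t)}L_{K(t+m)}\mathbb S).$$

*Proof.* Let $K$ be the given skeleton. We apply Theorem 4.5 to the restriction of $g$ in $\pi_0Y^K$. This gives an integer $d$, and a group $H$ for each large $\ell$. Put $E=E(C,\Gamma_t)$ and $\Delta=H\times P$. Then $g$ is nonzero in $\pi_0(\tau_{\le2d}E\otimes Y)^{h\Delta}$.

Choose $\sigma$, independent of $\ell$, such that $\tau_{\le2d}E\otimes Y$ has no homotopy in degrees $\ge\sigma$. Then $g$ is nonzero in $\pi_0(\tau_{<\sigma}(E\otimes Y))^{h\Delta}$. We may assume $t\ge\sigma$.

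Let $\{M_I\}$ be the tower of §2 of type $t$. The spectra $E\otimes Y\otimes M_I$ and $(\tau_{<\sigma}(E\otimes Y\otimes M_I))^{h\Delta}$ have homotopy groups of finite length over $W(C)$. So the limit over $I$ commutes with truncation and has no $\lim^1$ terms. Hence, for some $M=M_I$, the class $g$ is nonzero in
$$\pi_0(\tau_{<\sigma}(E\otimes Y\otimes M))^{h\Delta}.$$

Consider the equivariant map
$$\tau_{<\sigma}(E\otimes Y\otimes M)\longrightarrow\lim_{\mathcal U}\tau_{<\sigma}(\mathcal E\otimes Y\otimes M).$$
A composition series of $\pi_j(E\otimes Y\otimes M)$ gives a finite filtration of the presheaf $\pi_j(\mathcal E\otimes Y\otimes M)$ with quotients $\mathcal O_v$. The derived limit of $\mathcal O_v$ over $\mathcal U$ is $R\Gamma(U,\mathcal O_v)$. By Proposition 5.2, the cofiber of the map has homotopy only in degrees at most $(\sigma-1)-(t+1)\le-2$. So the map is an isomorphism on $\pi_0$ of homotopy fixed points.

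It follows that $g$ is nonzero in $\pi_0(Y\otimes M\otimes\mathbb B)$. By Proposition 5.4 this class is the image of $\theta(g)$. ∎

## 6 The generating hypothesis for generalized Moore spectra

In this section we combine the results of §3 and §5, and we deduce the algebraic model of finite spectra.

**Theorem 6.1.** *Let $f:X\to Y$ be an essential map of finite $p$-local spectra. There is $m\geq1$ with the following property. For all large $\ell$, and $n=\ell(p^\ell-1)+m$, there is a generalized Moore spectrum $M$ of type $n$ such that the composite*
$$\pi_*(X\otimes M)\xrightarrow{f_*}\pi_*(Y\otimes M)\longrightarrow\pi_*L_{K(n)}(Y\otimes M)$$
*is nonzero.*

*Proof.* Take $m$, $P$ and $g$ as in Proposition 3.3. After suspending $f$, we may assume that $g$ has degree $0$. Put $t=\ell(p^\ell-1)$. We have a class
$$\theta(g)\in\pi_0(X\otimes L_{T(t)}L_{T(n)}\mathbb S),$$
and $f_*\theta(g)=\theta(f_*g)$. By Theorem 5.5 applied to $f_*g$, the hypothesis of Lemma 2.1 holds for large $\ell$. The theorem follows from that lemma. ∎

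Let $\mathcal M$ be the full subcategory of the stable homotopy category on the spectra $\Sigma^iDM$, where $i\in\mathbb Z$ and $M$ is a generalized Moore spectrum. For a spectrum $X$, let $h_X$ be the additive presheaf $[-,X]$ on $\mathcal M$. Its values are the groups $\pi_i(X\otimes M)$.

**Theorem 6.2.** *For finite $p$-local spectra $X$ and $Y$, the map $[X,Y]\to\mathrm{Hom}(h_X,h_Y)$ is a bijection. In particular $X\simeq Y$ if and only if $h_X\cong h_Y$.*

*Proof.* The map is injective by Theorem 6.1. For surjectivity we follow Freyd [Fre].

Let $\phi:h_X\to h_Y$ be a map of presheaves. Take a finite family of maps $x_a:Z_a\to X$ with $Z_a\in\mathcal M$, and let $F$ be the fiber of $\bigoplus Z_a\to X$. By naturality of $\phi$, the composite
$$F\longrightarrow\bigoplus Z_a\xrightarrow{(\phi(x_a))}Y$$
induces zero on $h_F$. Since $F$ is finite, this composite is null by Theorem 6.1. So there is $f:X\to Y$ with $fx_a=\phi(x_a)$ for all $a$.

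If the family contains generators of $\pi_*X\otimes\mathbb Q$, two such maps differ by a torsion element of $[X,Y]$. The set of such $f$ is then finite and nonempty. The intersection of these sets over all such families is nonempty, and any element of it induces $\phi$. ∎

## 7 Proof of Proposition 5.2

In this section we prove Proposition 5.2. In §7.1 we show that restriction to a sufficiently small disc kills reduced cohomology. In §7.2 we use this to bound local cohomology in $\mathcal N$.

Throughout, $S=\mathrm{Spa}(R,R^+)$ is an affinoid perfectoid space over $C$, with its untilt $S^\sharp$ over $\mathbb C_p$. Discs and affine lines are taken over $S^\sharp$ and regarded as v-sheaves. All cohomology has coefficients in $\mathcal O_v$. Reduced cohomology means the cohomology of the cone $\widetilde{R\Gamma}$ of $R\to R\Gamma$.

### 7.1 Discs

**Lemma 7.1.** *Restriction from a closed disc of radius $\rho$ to a closed subdisc of radius at most $|p|^3\rho$ is zero on reduced cohomology.*

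*Proof.* We may take the discs to be $\{|T|\le1\}$ and $\mathbb D=\{|T-1|\le|p|^3\}$. The inclusion factors through the circle $\mathbb T=\{|T|=1\}$.

Adjoining all $p$-power roots of $T$ gives a $\mathbb Z_p$-torsor over $\mathbb T$. It is affinoid perfectoid, with tilted ring $R\langle T^{\pm1/p^\infty}\rangle$. A generator $\gamma$ acts by $T^a\mapsto\varepsilon^aT^a$, where $\varepsilon=(1,\zeta_p,\dots)\in C$. So $R\Gamma(\mathbb T)$ is the two-term complex given by $\gamma-1$ on this ring, and $H^0(\mathbb T)=R$. It remains to show that $H^1(\mathbb T)\to H^1(\mathbb D)$ is zero.

On $\mathbb D$ the binomial series gives a $p$th root of $T$ which is congruent to $1$ modulo $p$. This reduces the torsor to $p\mathbb Z_p$. On the reduced torsor the tilted coordinate satisfies
$$|T-1|\le|p|^p\le|\varepsilon-1|.$$
Hence $|T^a-1|\le|\varepsilon^a-1|$ for all $a\in\mathbb Z[1/p]$.

The restriction of the class of $\sum r_aT^a$ is represented by
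$$(1+\gamma+\dots+\gamma^{p-1})\sum_ar_aT^a=(\gamma^p-1)\sum_{a\ne0}r_a\frac{T^a-1}{\varepsilon^a-1}.$$
The series on the right converges, so this class is zero. ∎

It follows that $R\Gamma(\mathbb A^1)=R$.

Let $F=\mathbb Q_{p^t}$. On the Fargues–Fontaine curve for $F$ we have the sequence $0\to\mathcal O(-1)\to\mathcal O\to\mathcal O_{S^\sharp}\to0$, and $\mathcal O(-1)$ pushes forward to $\mathcal O(-1/t)$. This gives an isomorphism of sheaves of $\mathbb Q_p$-vector spaces
$$\mathcal N_S\cong\mathbb A^1/F$$
(see [FS, §II.2], [BMR+]).

For a lattice $F_0\subset F$, the continuous cohomology $H^*(F_0,R)$ with trivial action is an exterior algebra on $t$ generators. Restriction from $F_0$ to $pF_0$ is zero in positive degrees. By duality, corestriction from $pF_0$ to $F_0$ is zero in degrees less than $t$. The first of these facts gives $R\Gamma(\mathcal N_S)=R$.

### 7.2 Local cohomology

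Fix a radius $\rho$ and a lattice $F_0\subset F$ contained in the disc of radius $\rho$. Put $F_j=p^jF_0$. Let $B_j\subset\mathbb A^1$ be the closed subset of points whose rank one generization satisfies $|T|\le|p|^j\rho$. The group $F_j$ preserves $B_j$. We put
$$K_j=R\Gamma\big(F_j,R\Gamma_{B_j}(\mathbb A^1)\big).$$
These complexes form a tower, by enlargement of supports followed by corestriction.

**Lemma 7.2.** *The tower $\{H^i(K_j)\}_j$ is pro-zero for $i\le t+1$.*

*Proof.* By excision we have equivariant fiber sequences
$$R\Gamma_{B_j}(\mathbb A^1)\longrightarrow\widetilde{R\Gamma}(\mathbb P^1)\longrightarrow\widetilde{R\Gamma}(\mathbb P^1\setminus B_j).$$
By the primitive comparison theorem [Sch1] and base change, the middle term is $R[-2]$, and translations act trivially on it. By the remark on corestriction, its $F_j$-cohomology is pro-zero in degrees less than $t+2$.

The space $\mathbb P^1\setminus B_j$ is an open disc. By Lemma 7.1, restriction from $\mathbb P^1\setminus B_{j+4}$ to $\mathbb P^1\setminus B_j$ is zero on reduced cohomology. This holds over every affinoid perfectoid base, in particular over $S\times F_{j'}^{\,a}$ for all $a\geq 0$.

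By the Čech spectral sequence, the restriction from $\mathbb P^1\setminus B_{j'}$ to $\mathbb P^1\setminus B_j$ is therefore zero on reduced $F_{j'}$-equivariant cohomology of degree $i$, once $j'\ge j+4(i+1)$. So the $F_j$-cohomology of the third term is pro-zero in every degree. The long exact sequence gives the lemma. ∎

*Proof of Proposition 5.2.* Let $U_m\to U_{m-1}$ be the projection, where $U_0=\mathrm{Spd}\,C$. Let $S\to U_{m-1}$ be a map with $S$ strictly totally disconnected. By the Leray spectral sequence and induction on $m$, it suffices to show that the reduced cohomology of $U_m\times_{U_{m-1}}S$ vanishes in degrees at most $t$. We may replace $S$ by the members of a finite clopen cover.

Lift the $m-1$ given sections of $\mathcal N_S$ to $\mathbb A^1$. Together with $F$ they define a linear map $v\mapsto z_v$ from $V=F\oplus\mathbb Q_p^{m-1}$ to $\mathbb A^1(S)$, which is injective at every point of $S$. Let $Z\subset\mathbb A^1$ be the closed subset which it defines. Then
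$$U_m\times_{U_{m-1}}S=\mathcal N_S\setminus(Z/F).$$
Since $R\Gamma(\mathcal N_S)=R$, we have to show that $H^i_{Z/F}(\mathcal N_S)=0$ for $i\le t+1$.

Let $s$ be a rank one point of $S$. The function $v\mapsto|z_v(s)|$ is a norm on $V$, and its nonzero values lie in finitely many cosets of $|p|^{\mathbb Z}$. Choose a radius $\rho\in|p|^{\mathbb Q}$ outside these cosets. Let $V_0$ be the lattice on which the norm is less than $\rho$.

By compactness, after shrinking $S$ around $s$ we have $|z_v|<\rho$ for $v\in V_0$ and $|z_v|>\rho$ for $v\notin V_0$, at every rank one point. Put $V_j=p^jV_0$ and $F_0=F\cap V_0$.

The set $Z+B_j$ is a locally finite disjoint union of translates of $B_j$, indexed by $V/V_j$. Hence
$$H^i_{(Z+B_j)/F}(\mathcal N_S)=\prod_{V/(V_j+F)}H^i(K_j).$$
Each component of a transition map is a finite sum of translates of the transition map of $\{H^i(K_j)\}$. By Lemma 7.2 this tower is pro-zero for $i\le t+1$.

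The complement of $Z$ is the increasing union of the complements of the sets $Z+B_j$. So $R\Gamma_{Z/F}(\mathcal N_S)$ is the derived limit of the complexes $R\Gamma_{(Z+B_j)/F}(\mathcal N_S)$. Its cohomology therefore vanishes in degrees at most $t+1$. ∎
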